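# Solovay's theorem and the strong tree property

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove in ZFC that the strong tree property at a regular cardinal κ ≥ ℵ₂ implies pp(μ) = μ⁺ for every singular μ > κ that is not a fixed point of the ℵ-function. In particular, the strong tree property at a single ℵₙ implies the Singular Cardinals Hypothesis below the first fixed point. If ℵ_ω is a strong limit, it therefore refutes the tree property at ℵ_{ω+2}. We also prove the full analogue of Solovay's theorem, with no restriction on μ, when κ is weakly inaccessible, and for arbitrary κ under either a reflection or an approachability hypothesis.

## 1. Introduction

Throughout, κ ≥ ℵ₂ is regular. A set is *small* if it has size less than κ, and $P_\kappa X$ is the family of small subsets of $X$.

A *thin $(\kappa,X)$-tree* is a sequence $\langle T_x : x\in P_\kappa X\rangle$ such that each $T_x$ is a nonempty small family of subsets of $x$, and $t\cap x\in T_x$ whenever $x\subseteq y$ and $t\in T_y$. A *cofinal branch* is a set $b\subseteq X$ with $b\cap x\in T_x$ for all $x$. The principle TP(κ,λ) says that every thin (κ,λ)-tree has a cofinal branch. It implies TP(κ,λ′) for κ ≤ λ′ ≤ λ, and TP(κ,κ) is the ordinary tree property.

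The cardinal κ has the *strong tree property* if TP(κ,λ) holds for all λ ≥ κ. The *super tree property*, ITP, is a strengthening, so all our results apply to it. For inaccessible κ, the strong tree property is equivalent to strong compactness [9]. Both properties can also hold at small cardinals [23].

Solovay [18] proved that if κ is strongly compact, then $\lambda^{<\kappa}=\lambda$ for all regular λ ≥ κ. Hence the Singular Cardinals Hypothesis (SCH) holds above κ. Hayut and Unger [8] showed that other consequences of large cardinals at singulars do not follow from the tree properties: ITP at every ℵₙ, n ≥ 2, is consistent with $\square^*_{\aleph_\omega}$ and with a very good scale at ℵ_ω. Two central questions remained; see [4, 7, 11].

**Question 1.** Does the strong or super tree property at κ imply SCH above κ?

**Question 2.** Can either property hold at every regular cardinal κ ≥ ℵ₂?

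### Previous results

SCH is known to follow from several other compactness principles:

- the slender-list principle ISP (Viale [22] and Krueger [10]);
- a weakening of ISP (Lambie-Hanson and Stejskalová [12]);
- a two-cardinal narrow system property (Lambie-Hanson [11]).

Matet [13] derived related conclusions from piece selection principles. The trees that arise from these methods need not be thin, and Adkisson [3] records Question 1 as open for both properties. To my knowledge, it was not known whether ITP at every ℵₙ, n ≥ 2, implies SCH at ℵ_ω.

Toward Question 2, ITP can hold at all ℵₙ, n ≥ 2 (Fontanella [6], Unger [20]). It can also hold on any countable initial segment of the successors of singulars (Adkisson [2]). Cummings, Hayut, Magidor, Neeman, Sinapova and Unger obtained ITP at $\aleph_{\omega^2+1}$ together with the failure of SCH at $\aleph_{\omega^2}$ [4]. They also obtained the ordinary tree property at all regular cardinals in $[\aleph_2,\aleph_{\omega^2+3}]$, with $\aleph_{\omega^2}$ a strong limit [5].

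### New results

Our first theorem answers Question 1 positively at every singular cardinal that is not a fixed point of the ℵ-function.

**Theorem A.** *Let μ > κ be singular with $\mu<\aleph_\mu$, and assume TP(κ,μ). Then* pp(μ) = μ⁺. *Moreover,*
$$\operatorname{cf}([\mu]^\rho,\subseteq)=\mu^+$$
*for every cardinal ρ < μ such that ρ⁺ ≥ κ and there are at most ρ cardinals between ρ and μ. For such ρ we have $\mu^{\operatorname{cf}\mu}=\mu^+\cdot\rho^{\operatorname{cf}\mu}$. In particular, $2^\mu=\mu^+$ if μ is a strong limit.*

All sufficiently large ρ < μ satisfy the stated conditions. The assumption μ > κ is necessary by [4]. By [5], the ordinary tree property does not suffice.

The second theorem includes the fixed points. Write $u(\kappa,\lambda)$ for the cofinality of $(P_\kappa\lambda,\subseteq)$.

**Theorem B.** *Suppose that κ has the strong tree property and that one of the following holds.*

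*(i) κ is weakly inaccessible.*

*(ii) There is a stationary $S\subseteq\kappa$ such that every family of fewer than κ stationary subsets of $S$ reflects simultaneously.*

*(iii) For every singular λ > κ with* cf λ < κ, *the set $\{\delta<\lambda^+:\operatorname{cf}\delta=\kappa\}$ belongs to the approachability ideal $I[\lambda^+]$.*

*Then, for every regular λ ≥ κ,*
$$u(\kappa,\lambda)=\lambda\qquad\text{and}\qquad\lambda^{<\kappa}=\lambda\cdot2^{<\kappa}.$$
*For every singular μ > κ we have* pp(μ) = μ⁺, *and $2^\mu=\mu^+$ if μ is a strong limit.*

Case (i) extends Solovay's theorem from strongly to weakly inaccessible cardinals. Case (ii) concerns only subsets of κ. Case (iii) holds if $\square^*_\lambda$ holds at the relevant λ.

These theorems impose strong restrictions on Question 2.

**Corollary C.**

1. *If some ℵₙ, n ≥ 2, has the strong tree property, then SCH holds below the first fixed point of the ℵ-function.*
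2. *If κ has the strong tree property and μ > κ is a singular strong limit with $\mu<\aleph_\mu$, then there is a special $\mu^{++}$-Aronszajn tree. Thus the analogue of the theorem of [5] for the strong tree property is refutable in ZFC.*
3. *If every regular cardinal κ ≥ ℵ₂ has the strong tree property, then there is no weakly inaccessible cardinal, every singular strong limit is a fixed point of the ℵ-function, and both (ii) and (iii) fail for every κ.*

We do not settle either question in full. Question 1 remains open when μ is a fixed point and κ is a successor cardinal satisfying neither (ii) nor (iii). Question 2 remains open in the situation described by Corollary C(3).

Both theorems use the overall strategy of Viale's covering-matrix argument [21]. The new ingredient is the construction of matrices whose rows have few traces on small sets. Such matrices give thin trees.

## 2. Preliminaries

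"Almost all $n$" means all but finitely many $n<\omega$. An ordinal α is a *limit point* of $R$ if $\alpha=\sup(R\cap\alpha)>0$.

### 2.1. Thin families

For a family of sets $\mathcal F$, let $\mathcal F{\restriction}x=\{A\cap x:A\in\mathcal F\}$ be its set of *traces* on $x$. Call $\mathcal F$ *thin* if $\mathcal F{\restriction}x$ is small for every small $x$.

The following lemma is our only use of the strong tree property.

**Lemma 2.1.** *Assume TP(κ,λ). Let $E$ be a nonempty set of ordinals, and let $A(n,\beta)\subseteq\lambda$ for $n<\omega$ and $\beta\in E$. Suppose that:*

1. *For each $n$, the family $\mathcal F_n=\{A(n,\beta):\beta\in E\}$ is thin.*
2. *For each $x\in P_\kappa\lambda$ there is $\beta_x\in E$ such that, for every $\beta\ge\beta_x$ in $E$, we have $A(n,\beta)\cap x=A(n,\beta_x)\cap x$ for almost all $n$.*

*Then there are sets $b_n\subseteq\lambda$ such that, for every $x\in P_\kappa\lambda$:*

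*(a) $b_n\cap x\in\mathcal F_n{\restriction}x$ for every $n$;*

*(b) for every $\beta\ge\beta_x$ in $E$, we have $b_n\cap x=A(n,\beta)\cap x$ for almost all $n$.*

*Proof.* Let $G_x$ be the set of all $t\in\prod_n(\mathcal F_n{\restriction}x)$ such that $t(n)=A(n,\beta_x)\cap x$ for almost all $n$. This set is nonempty. It is small because κ is regular and uncountable. If $x\subseteq y$ and $t\in G_y$, then $\langle t(n)\cap x:n<\omega\rangle\in G_x$, by hypothesis 2 applied with $\beta=\max(\beta_x,\beta_y)$.

For small $w\subseteq\omega\times\lambda$, let $x(w)$ be its projection to λ, and put
$$T_w=\Big\{w\cap\bigcup_n(\{n\}\times t(n)):t\in G_{x(w)}\Big\}.$$
This is a thin $(\kappa,\omega\times\lambda)$-tree. Let $b$ be a cofinal branch, and put $b_n=\{\alpha:(n,\alpha)\in b\}$. Taking $w=\omega\times x$ gives $\langle b_n\cap x:n<\omega\rangle\in G_x$, which yields (a) and (b). ∎

### 2.2. Facts from pcf theory

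We use the following theorems of Shelah [17]. All are proved in [1].

A set $a$ of regular cardinals is *progressive* if $|a|<\min a$. The set $\operatorname{pcf}(a)$ consists of the cofinalities of the ultraproducts $\prod a/D$, and $J_{<\lambda}[a]=\{c\subseteq a:\operatorname{pcf}(c)\subseteq\lambda\}$. A *scale* is an increasing cofinal sequence. In (P1)–(P4), $a$ is progressive.

- **(P1)** $\prod a/J_{<\lambda}[a]$ is λ-directed. The set $\operatorname{pcf}(a)$ has a maximum. If this maximum is λ, then $\prod a/J_{<\lambda}[a]$ has a scale of length λ.
- **(P2)** For $\lambda\in\operatorname{pcf}(a)$ there is $b\subseteq a$ with $\max\operatorname{pcf}(b)=\lambda$ and $\lambda\notin\operatorname{pcf}(a\setminus b)$.
- **(P3)** If $d\subseteq\operatorname{pcf}(a)$ is progressive, then $\operatorname{pcf}(d)\subseteq\operatorname{pcf}(a)$.
- **(P4)** If $a$ is an interval of regular cardinals, so is $\operatorname{pcf}(a)$.
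- **(P5)** If μ is singular of uncountable cofinality, there is a club $C\subseteq\mu$ of cardinals such that $\prod_{\nu\in C}\nu^+$ has a scale of length μ⁺ modulo bounded sets.
- **(P6)** Let μ be singular and ρ < μ infinite. If the set $a$ of regular cardinals in $(\rho,\mu)$ has size at most ρ, then $\operatorname{cf}([\mu]^\rho,\subseteq)=\max\operatorname{pcf}(a)$.
- **(P7)** For regular τ there is a sequence $\langle c_\eta:\eta<\tau^{++},\ \operatorname{cf}\eta=\tau\rangle$ such that $c_\eta$ is club in η of order type τ, and every club in $\tau^{++}$ contains some $c_\eta$.

Recall that pp(μ) is the supremum of the cofinalities of $\prod a/D$, where $a$ is a set of cf μ regular cardinals cofinal in μ, and $D$ is an ultrafilter on $a$ containing no bounded set.

We also use an elementary observation. If $c$ is a set of regular cardinals unbounded in a singular cardinal ν, then $\operatorname{pcf}(c)$ has an element ≥ ν⁺. Any ultrafilter containing the tails of $c$ witnesses this.

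## 3. Proof of Theorem A

We first show that, under the strong tree property, the cofinality of a countable product cannot drop when each factor is replaced by its successor. We then show that a counterexample to Theorem A produces such a drop.

### 3.1. Thin families on the successor of a regular cardinal

The following construction is a variant of Shelah's construction of partial squares [16].

Let σ ≥ ℵ₂ be regular. Fix surjections $e_\gamma:\sigma\to\gamma$ for $0<\gamma<\sigma^+$, and let $e_0=\emptyset$. For ξ < σ, call $R\subseteq\sigma^+$ *ξ-coherent* if
$$R\cap\alpha=e_\alpha[\xi]$$
whenever $\alpha\in R$ or α is a limit point of $R$ of cofinality ω. The empty set is ξ-coherent.

**Lemma 3.1.**

1. *For fixed ξ, the ξ-coherent sets have at most $|x|+\aleph_0$ traces on any $x\subseteq\sigma^+$.*
2. *For each $\gamma<\sigma^+$ there is a club $C_\gamma\subseteq\sigma$ such that $e_\gamma[\xi]$ is ξ-coherent for all $\xi\in C_\gamma$ of uncountable cofinality.*

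*Proof.* (1) Two ξ-coherent sets agree below any common limit point α. If cf α = ω, this is immediate from the definition. If cf α > ω, their common limit points below α form a club in α, and unboundedly many members of this club have cofinality ω.

Now let $R$ be ξ-coherent with $R\cap x\ne\emptyset$. If $R\cap x$ has a maximum α, then $R\cap x=(e_\alpha[\xi]\cup\{\alpha\})\cap x$. Otherwise $\alpha=\sup(R\cap x)$ is a limit point of both $R$ and $x$, and $R\cap x$ is determined by α by the preceding paragraph. Since $x$ has at most $|x|$ limit points, (1) follows.

(2) Assume γ > 0. For ζ < σ, put $\alpha_\zeta=e_\gamma(\zeta)$ and consider these requirements on ξ:

- $e_\gamma[\xi]\cap\alpha_\zeta=e_{\alpha_\zeta}[\xi]$;
- every limit point of $e_\gamma[\zeta]$ below γ belongs to $e_\gamma[\xi]$.

The first holds on a club, since its two sides are continuous filtrations of $\alpha_\zeta$ by sets of size less than σ. The second holds on a tail. By diagonal intersection, there is a club $C_\gamma$ such that each $\xi\in C_\gamma$ meets both requirements for every ζ < ξ.

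Let $\xi\in C_\gamma$ have uncountable cofinality, and put $R=e_\gamma[\xi]$. The first requirement gives coherence at members of $R$. A limit point α of $R$ of cofinality ω is a limit point of $e_\gamma[\zeta]$ for some ζ < ξ. So either $\alpha\in R$ or α = γ. In both cases $R\cap\alpha=e_\alpha[\xi]$. ∎

### 3.2. A drop in cofinality gives a thin tree with no branch

**Proposition 3.2.** *Let $\langle\sigma_n:n<\omega\rangle$ be a strictly increasing sequence of regular cardinals with $\sigma_0\ge\kappa$ and supremum μ. Let λ be regular. Suppose that, modulo finite sets,*

- *$\prod_n\sigma_n^+$ has a scale of length λ, and*
- *every subset of $\prod_n\sigma_n$ of size at most λ is bounded.*

*Then TP(κ,μ) fails.*

*Proof.* Let $\langle f_\beta:\beta<\lambda\rangle$ be a scale in $\prod_n\sigma_n^+$. Let $e^n_\gamma$ and $C^n_\gamma$ be as in §3.1 for $\sigma=\sigma_n$, and put $D_\beta(n)=C^n_{f_\beta(n)}$. For α < β < λ, choose $h_{\alpha\beta}\in\prod_n\sigma_n$ such that
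$$e^n_{f_\beta(n)}(h_{\alpha\beta}(n))=f_\alpha(n)\qquad\text{whenever }f_\alpha(n)<f_\beta(n).$$

Use the boundedness hypothesis to construct a pointwise strictly increasing sequence $\langle g_i:i<\omega_1\rangle$ in $\prod_n\sigma_n$ such that:

- $g_0$ eventually dominates every $h_{\alpha\beta}$;
- for every $i$ and β, the club $D_\beta(n)$ meets $[g_i(n),g_{i+1}(n))$ for almost all $n$.

Let $\xi_n=\sup_i g_i(n)$. Then $\xi_n<\sigma_n$ and $\operatorname{cf}\xi_n=\omega_1$.

Fix β. There is a single $m<\omega$ such that, for uncountably many $i$, the second requirement holds at every $n\ge m$. Hence $\xi_n\in D_\beta(n)$ for every $n\ge m$.

Define
$$A(n,\beta)=\begin{cases}e^n_{f_\beta(n)}[\xi_n]&\text{if }\xi_n\in D_\beta(n),\\ \emptyset&\text{otherwise.}\end{cases}$$
By Lemma 3.1, each $A(n,\beta)$ is a $\xi_n$-coherent subset of $\sigma_n^+$, and the family $\{A(n,\beta):\beta<\lambda\}$ is thin for each $n$. For α < β, the choice of $g_0$ and coherence give
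$$f_\alpha(n)\in A(n,\beta)\quad\text{and}\quad A(n,\beta)\cap f_\alpha(n)=A(n,\alpha)\qquad\text{for almost all }n.\tag{1}$$

For small $x\subseteq\mu$, choose $\beta_x$ such that $x\cap\sigma_n^+\subseteq f_{\beta_x}(n)$ for almost all $n$. By (1), $\beta_x$ satisfies the second hypothesis of Lemma 2.1.

Suppose that TP(κ,μ) holds, and let $\langle b_n:n<\omega\rangle$ be given by that lemma. By (a), $b_n\subseteq\sigma_n^+$. Also by (a), any two elements ζ < γ of $b_n$ lie in a common $\xi_n$-coherent set, so $\zeta\in e^n_\gamma[\xi_n]$. Every proper initial segment of $b_n$ therefore has size less than $\sigma_n$. It follows that $b_n$ is bounded in $\sigma_n^+$.

Choose α with $f_\alpha(n)>\sup b_n$ for almost all $n$. Let $x=\{f_\alpha(n):n<\omega\}$, and take $\beta>\max(\alpha,\beta_x)$. By (1) and (b),
$$f_\alpha(n)\in A(n,\beta)\cap x=b_n\cap x$$
for almost all $n$. This is a contradiction. ∎

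### 3.3. Finding a drop

*Proof of Theorem A.* Fix ρ as in the statement. Every limit cardinal $\nu\in(\rho,\mu]$ has cofinality at most ρ, and the set $a_\nu$ of regular cardinals in $(\rho,\nu)$ is progressive. We prove by induction on these ν that
$$\max\operatorname{pcf}(a_\nu)=\nu^+.$$
Since TP(κ,ν) holds for each of them, it suffices to give the induction step for ν = μ. Write $a=a_\mu$.

By the induction hypothesis, every bounded subset of $a$ has its pcf contained in μ. Thus $J_{<\mu^+}[a]$ is the ideal of bounded subsets of $a$. By (P4), $\mu^+\in\operatorname{pcf}(a)$. By (P2), there is a partition $a=b\cup c$ with
$$\max\operatorname{pcf}(b)=\mu^+\qquad\text{and}\qquad\mu^+\notin\operatorname{pcf}(c).$$
The set $b$ is unbounded in μ, and every unbounded subset of $b$ has μ⁺ in its pcf. If $c$ is bounded, we are done. Suppose that $c$ is unbounded.

Put
$$d=\{\nu^+:\nu<\mu\text{ is a limit point of }c\}.$$
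For each such ν, the set $\operatorname{pcf}(c\cap\nu)$ has an element ≥ ν⁺. By induction, that element is ν⁺. Hence $d\subseteq\operatorname{pcf}(c)$. Since $d\subseteq a$, (P3) gives
$$\mu^+\notin\operatorname{pcf}(d).\tag{2}$$

If cf μ > ω, the limit points of $c$ form a club in μ. Intersecting it with the club from (P5) gives $\mu^+\in\operatorname{pcf}(d)$, contrary to (2).

So cf μ = ω. By (2), $d\cap b$ is bounded in μ. Take any $\sigma\in c$ above $\sup(d\cap b)$. The least element of $b$ above σ has the form ν⁺ with ν ≥ σ. If ν were singular, all regular cardinals in $[\sigma,\nu)$ would belong to $c$, and we would have $\nu^+\in d\cap b$. So ν is regular, and therefore $\nu\in c$.

We can thus choose a strictly increasing sequence $\langle\sigma_n:n<\omega\rangle$, cofinal in μ, with
$$\sigma_n\in c\qquad\text{and}\qquad\sigma_n^+\in b.$$
The set $\{\sigma_n^+:n<\omega\}$ has maximal pcf μ⁺, and its ideal $J_{<\mu^+}$ consists of the finite sets. By (P1), $\prod_n\sigma_n^+$ has a scale of length μ⁺ modulo finite sets.

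On $\{\sigma_n:n<\omega\}$, the ideals $J_{<\mu^{++}}$ and $J_{<\mu^+}$ coincide, since $\mu^+\notin\operatorname{pcf}(c)$. Both consist of the finite sets. By (P1), $\prod_n\sigma_n$ is $\mu^{++}$-directed modulo finite sets. Proposition 3.2, with λ = μ⁺, now contradicts TP(κ,μ). This completes the induction.

The equation $\max\operatorname{pcf}(a)=\mu^+$ gives pp(μ) = μ⁺. By (P6), it also gives $\operatorname{cf}([\mu]^\rho,\subseteq)=\mu^+$. Since cf μ ≤ ρ, it follows that $\mu^{\operatorname{cf}\mu}=\mu^+\cdot\rho^{\operatorname{cf}\mu}$. If μ is a strong limit, then $2^\mu=\mu^{\operatorname{cf}\mu}=\mu^+$. ∎

## 4. Stabilization of matrices

At a fixed point, no tail of the regular cardinals below μ is progressive, so Theorem B needs a different construction. This section prepares for it. The arguments here adapt Shelah's club-guessing method and the work on covering matrices of Sharon and Viale [15] and Lambie-Hanson and Stejskalová [12].

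Let θ be an infinite regular cardinal, and let $E$ be club in an ordinal δ of uncountable cofinality. Consider sets $A(i,\beta)$ for $i<\theta$ and $\beta\in E$. Say that $\beta\in E$ *bounds* $u\subseteq E$ if there is $i_0<\theta$ such that
$$A(i,\alpha)\subseteq A(i,\beta)\qquad\text{for all }\alpha\in u\text{ and }i_0\le i<\theta.$$
Call $A$ a *θ-matrix on $E$* if:

- **(M1)** β bounds $\{\alpha\}$ whenever α < β are in $E$;
- **(M2)** every limit point β < δ of $E$ of uncountable cofinality bounds some club of β contained in $E$.

By (M1), if β bounds $u$, then so does every larger member of $E$.

Write $\alpha\sim_x\beta$ if $A(i,\alpha)\cap x=A(i,\beta)\cap x$ for all sufficiently large $i<\theta$. By (M1), the classes of this equivalence relation are intervals of $E$. The matrix *stabilizes on $x$* if one class contains a tail of $E$.

We may intersect all entries with $x$, or restrict to a smaller club. Both operations preserve (M1) and (M2), and neither affects whether the matrix stabilizes on $x$.

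**Lemma 4.1.** *Let $\tau>\theta+|x|$ be regular. Suppose that $\langle\beta_\xi:\xi<\tau\rangle$ is increasing in $E$, and each $\beta_\xi$ bounds $\{\beta_\zeta:\zeta<\xi\}$. Then a tail of the sequence lies in one $\sim_x$-class.*

*Proof.* The same $i_0$ witnesses the hypothesis for unboundedly many ξ. For these ξ, the sets
$$\{(i,z):i_0\le i<\theta,\ z\in A(i,\beta_\xi)\cap x\}$$
form an increasing chain of length τ of subsets of $\theta\times x$. This chain is eventually constant. The conclusion follows because the classes are intervals. ∎

**Lemma 4.2.** *A θ-matrix on a club of δ stabilizes on $x$ in each of these cases:*

*(a) $\operatorname{cf}\delta>(\theta+|x|)^{+3}$;*

*(b) $\operatorname{cf}\delta=\kappa>\theta+|x|$, and hypothesis (ii) of Theorem B holds.*

*Proof.* We may assume that all entries are subsets of $x$.

(a) Let $\tau=(\theta+|x|)^+$, and fix $\langle c_\eta\rangle$ as in (P7). Suppose that the matrix does not stabilize. Build a continuous increasing sequence $\langle\beta_\xi:\xi\le\tau^{++}\rangle$ in $E$ such that:

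- $\beta_{\xi+1}\not\sim_x\beta_\xi$;
- for each η, if some member of $E$ bounds $u_{\eta,\xi}=\{\beta_\zeta:\zeta\in c_\eta,\ \zeta\le\xi\}$, then $\beta_{\xi+1}$ does.

This is possible because each requirement is met by a tail of $E$, and $\tau^{++}<\operatorname{cf}\delta$.

By (M2), $\beta_{\tau^{++}}$ bounds a club of $\beta_{\tau^{++}}$. By (P7), it bounds $\{\beta_\zeta:\zeta\in c_\eta\}$ for some η. For this η, every $u_{\eta,\xi}$ is bounded by $\beta_{\xi+1}$. Consequently, if ξ′ is a successor element of $c_\eta$, then $\beta_{\xi'}$ bounds $\{\beta_\zeta:\zeta\in c_\eta\cap\xi'\}$.

Apply Lemma 4.1 to these successor elements. We obtain ξ < ζ with $\beta_\xi\sim_x\beta_\zeta$. Since classes are intervals, $\beta_\xi\sim_x\beta_{\xi+1}$, a contradiction.

(b) Passing to a subclub and reindexing, assume that $E=\delta=\kappa$. Let $S$ witness (ii), and put
$$S_{i,z}=\{\alpha\in S:z\in A(i,\alpha)\},\qquad R_i=\{z\in x:S_{i,z}\text{ is stationary}\}.$$
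There are fewer than κ pairs $(i,z)$, so one club avoids all the nonstationary sets $S_{i,z}$. Thus, for unboundedly many α, we have $A(i,\alpha)\subseteq R_i$ for all $i$. By (M1), every α < κ satisfies $A(i,\alpha)\subseteq R_i$ for all large $i$.

Choose β < κ of uncountable cofinality at which all the stationary sets $S_{i,z}$ reflect. By (M2), β bounds a club $C\subseteq\beta$, say from $i_0$ onward. If $i\ge i_0$ and $z\in R_i$, then $C$ meets $S_{i,z}$, so $z\in A(i,\beta)$. Therefore every α ≥ β satisfies $A(i,\alpha)=R_i$ for all large $i$. ∎

## 5. Proof of Theorem B

Assume the hypotheses of Theorem B. We show that $u(\kappa,\mu^+)\le\mu^+$ for every cardinal μ ≥ κ. Suppose otherwise, and let μ be the least counterexample.

### 5.1. The least counterexample has cofinality ω

We have $u(\kappa,\kappa)=\kappa$, and a small subset of a cardinal of cofinality at least κ is bounded. By minimality of μ, it follows that $u(\kappa,\lambda)\le\lambda$ whenever κ ≤ λ ≤ μ and cf λ ≥ κ. Also, $u(\kappa,\lambda)\le\lambda^+$ whenever κ ≤ λ < μ.

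Since $u(\kappa,\mu^+)\le\mu^+\cdot u(\kappa,\mu)$, we must have $u(\kappa,\mu)>\mu^+$. Hence cf μ < κ < μ.

Suppose that cf μ > ω. We use the standard argument for Silver's theorem. Fix a club $C$ and a scale $\langle f_\alpha:\alpha<\mu^+\rangle$ as in (P5). Shrinking $C$, assume that it has order type cf μ and that min $C$ > κ. For $\nu\in C$, let $\{s^\nu_\xi:\xi<\nu^+\}$ be cofinal in $P_\kappa\nu$. Fix surjections $e^\nu_\gamma:\nu\to\gamma+1$ for $\gamma<\nu^+$. For $\alpha<\mu^+$ and $\nu_0\in C$, put
$$Y_{\alpha,\nu_0}=\bigcup\big\{s^\nu_\xi:\nu\in C\setminus\nu_0,\ \xi\in e^\nu_{f_\alpha(\nu)}[\nu_0]\big\}.$$
This set has size at most $\nu_0$.

Given $x\in P_\kappa\mu$, choose $\xi(\nu)$ with $x\cap\nu\subseteq s^\nu_{\xi(\nu)}$. Then choose α with $\xi(\nu)<f_\alpha(\nu)$ for all large $\nu\in C$. By Fodor's lemma, there is $\nu_0\in C$ such that $\xi(\nu)\in e^\nu_{f_\alpha(\nu)}[\nu_0]$ for unboundedly many ν. Thus $x\subseteq Y_{\alpha,\nu_0}$.

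There are at most μ⁺ sets $Y_{\alpha,\nu_0}$, and each $P_\kappa Y_{\alpha,\nu_0}$ has cofinality less than μ. This gives $u(\kappa,\mu)\le\mu^+$, a contradiction. Hence cf μ = ω.

### 5.2. A long sequence of models

Fix a sequence $\langle a_\xi:\xi<\mu\rangle$, with $a_\xi\in P_\kappa\xi$, such that for every cardinal λ,
$$\kappa\le\operatorname{cf}\lambda\le\lambda<\mu\quad\Longrightarrow\quad\{a_\xi:\xi<\lambda\}\text{ is cofinal in }P_\kappa\lambda.\tag{3}$$
To obtain it, put $a_\xi=\xi$ for ξ < κ. For each cardinal $\nu\in[\kappa,\mu)$, use the indices in $[\nu,\nu^+)$ to list a cofinal subset of $P_\kappa(\nu^+)$, with each member appearing cofinally often. Then intersect the ξ-th entry with ξ.

In case (iii), also fix witnesses to approachability for each singular $\lambda\in(\kappa,\mu]$ with cf λ < κ. These consist of a club $D^\lambda\subseteq\lambda^+$ and a sequence $\langle z^\lambda_\eta:\eta<\lambda^+\rangle$ with the following property. Every $\iota\in D^\lambda$ of cofinality κ has a cofinal subset of order type κ whose proper initial segments all belong to $\{z^\lambda_\eta:\eta<\iota\}$.

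Let $p$ code κ, μ and these choices, and let χ be a sufficiently large regular cardinal. Call $K\prec H(\chi)$ *suitable* if:

- $p\in K$, $\kappa\subseteq K$ and $|K|=\kappa$;
- every small subset of $K$ is contained in a small member of $K$.

Every element of $H(\chi)$ belongs to a suitable model. Indeed, take the union of an increasing chain $\langle M_i:i<\kappa\rangle$ of small elementary submodels containing that element and $p$, with $i\subseteq M_i$ and $M_i\in M_{i+1}$. Note that every member of a suitable $K$ of size at most κ is a subset of $K$.

Recursively choose suitable models $K_\gamma$, for $\gamma<\mu^+$, such that
$$\langle K_\beta:\beta<\gamma\rangle\in K_\gamma.$$
This is a long approximation sequence in the sense of Milovich [14], and our use of ordinal normal forms below follows his method. We have $\gamma\in K_\gamma$, and
$$\beta\in K_\gamma\cap\gamma\quad\Longrightarrow\quad K_\beta\subseteq K_\gamma.\tag{4}$$

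Put $\mathcal K_\delta=\{K_\gamma:\gamma<\delta\}$. Our main task is to prove that $\mathcal K_{\mu^+}$ is thin. The key fact is that a new model adds no trace on a set that is already covered.

**Lemma 5.1.** *Suppose that $\mathcal K_\gamma$ is thin, and that $x$ is a small subset of $K_\alpha$ for some α < γ. Then $K_\gamma\cap x\in\mathcal K_\gamma{\restriction}x$.*

*Proof.* Choose a small $z\in K_\gamma$ with $x\cap K_\gamma\subseteq z$. The set $\mathcal K_\gamma{\restriction}z$ is small and belongs to $K_\gamma$, so it is a subset of $K_\gamma$. In particular, $K_\alpha\cap z\in K_\gamma$.

By elementarity, there is $\beta\in K_\gamma\cap\gamma$ with $K_\beta\cap z=K_\alpha\cap z$. Using (4),
$$x\cap K_\gamma\subseteq K_\alpha\cap z\subseteq K_\beta\subseteq K_\gamma.$$
Thus $x\cap K_\gamma=x\cap K_\beta$. ∎

### 5.3. Blocks and matrices

A *multiple* of an ordinal λ means an ordinal of the form $\lambda\cdot\eta$. We write Cantor normal forms as finite nonincreasing sums of powers of ω. Suppose that ι is a power of ω, β is a multiple of ι, and ξ < ι. Then the normal form of β + ξ is that of β followed by that of ξ. Hence
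$$\beta,\xi\in K_{\beta+\xi}.\tag{5}$$
Every uncountable cardinal is a power of ω.

Let λ be a cardinal with κ ≤ cf λ ≤ λ < μ, and let $\beta<\mu^+$ be a multiple of λ. Define
$$N_\lambda(\beta)=\bigcup_{\xi<\lambda}K_{\beta+\xi}.$$

**Lemma 5.2.** *Let $N=N_\lambda(\beta)$.*

1. *$N\prec H(\chi)$, and every small subset of $N$ is contained in $K_{\beta+\xi}$ for some ξ < λ.*
2. *$\lambda\subseteq N$. Hence every member of $N$ of size at most λ is a subset of $N$.*
3. *If $\alpha\in N\cap\beta$, then $K_\alpha\subseteq N$.*

*Proof.* For ξ < λ, the model $K_{\beta+\xi}$ contains β and ξ, by (5). It therefore contains β + ζ for every $\zeta\in a_\xi$. By (4), $K_{\beta+\zeta}\subseteq K_{\beta+\xi}$ for all these ζ. Now (3) shows that $\{K_{\beta+\xi}:\xi<\lambda\}$ is κ-directed under inclusion. This proves the first assertion. The second follows from (5), and the third from (4). ∎

Next, consider the following configuration.

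> (∗) λ is a cardinal with κ ≤ λ ≤ μ. The ordinal ι is a power of ω with λ < ι ≤ λ⁺. The ordinal δ₀ is a multiple of ι, and δ = δ₀ + ι ≤ μ⁺.

Let $E$ be the set of multiples of λ in $(\delta_0,\delta)$. It is club in δ. For $\beta\in E$, we have β + λ < δ, and $\delta_0\in K_\beta$ by (5). The interval $[\delta_0,\beta)$ has size λ. Thus
$$K_\beta\text{ contains }\delta_0,\ \lambda,\text{ and a bijection from }\lambda\text{ onto }[\delta_0,\beta).\tag{6}$$

Suppose in addition that θ = cf λ < κ. Fix an increasing sequence $\langle\lambda_i:i<\theta\rangle$ of regular cardinals cofinal in λ, with $\lambda_0\ge\kappa$. Every multiple of λ is a multiple of each $\lambda_i$, so we may define
$$A(i,\beta)=N_{\lambda_i}(\beta)\qquad(i<\theta,\ \beta\in E).$$
These sets increase with $i$, and they all include $K_\beta$.

**Lemma 5.3.** *Assume (∗) and θ =* cf λ < κ.

1. *If $\beta\in E$ and $\delta_0\le\alpha<\beta$, then $K_\alpha\subseteq A(i,\beta)$ for all large $i$.*
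2. *If α < β are in $E$ and $\alpha\in A(i,\beta)$, then $A(i,\alpha)\subseteq A(i,\beta)$.*
3. *$A$ is a θ-matrix on $E$.*
4. *If* cf δ = κ, *then $A$ stabilizes on every small set.*

*Proof.* For the first assertion, (6) gives $\alpha\in A(i,\beta)$ for all large $i$. Now apply Lemma 5.2(3).

For the second, $\alpha+\xi\in A(i,\beta)\cap\beta$ for every $\xi<\lambda_i$. Again apply Lemma 5.2(3).

The first two assertions give (M1), since $\alpha\in K_\alpha$. For (M2), let β < δ be a limit point of $E$ of uncountable cofinality. The model $K_\beta$ contains a club $C\subseteq\beta$ of order type cf β. We have cf β < λ, because λ is singular. So $C\subseteq A(i,\beta)$ for all large $i$, and β bounds $C\cap E$ by the second assertion.

It remains to prove the fourth assertion. In case (i) of Theorem B, it follows from Lemma 4.2(a), since κ is a limit cardinal. In case (ii), it is Lemma 4.2(b).

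Assume case (iii). Here cf ι = κ, so ι < λ⁺. We claim that there is a cofinal $Z\subseteq\iota$ of order type κ, each of whose proper initial segments is contained in some $A(i,\beta)$.

Suppose first that $\iota\in D^\lambda$, and let $Z$ witness its approachability. A proper initial segment of $Z$ has the form $z^\lambda_\eta$ with η < ι. Choose $\beta\in E$ above $\delta_0+\eta$. By (6), for all large $i$ the model $A(i,\beta)$ contains λ and η. It therefore contains the small set $z^\lambda_\eta$, both as an element and as a subset.

Suppose instead that $\iota\notin D^\lambda$. Choose $\beta=\delta_0+\beta'\in E$ with $\beta'>\sup(D^\lambda\cap\iota)$. The ordinal $\min(D^\lambda\setminus\beta')$ belongs to $K_\beta$, exceeds ι, and has size λ. So $\iota\in A(i,\beta)$ for some $i$. This model contains a cofinal $Z\subseteq\iota$ of order type κ, and hence includes it. This proves the claim.

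For η < ι, let $\varphi(\eta)$ be the least multiple of λ above $\delta_0+\eta$. Every $A(i,\beta)$ is closed under φ, by (6). Thus $Z'=\varphi[Z]$ is a cofinal subset of $E$ of order type κ, and each proper initial segment $u$ of $Z'$ is contained in some $A(i,\beta)$.

If $\gamma\in E$ exceeds both β and sup $u$, then (M1) gives $u\subseteq A(j,\gamma)$ for all large $j$. So γ bounds $u$, by the second assertion. We can therefore choose an increasing κ-sequence in $Z'$, each term of which bounds the set of earlier terms. This sequence is cofinal in δ. Lemma 4.1, with τ = κ, gives stabilization. ∎

### 5.4. The family of models is thin

**Proposition 5.4.** *$\mathcal K_\delta$ is thin for every $\delta\le\mu^+$.*

*Proof.* We argue by induction on δ. The zero and successor cases are immediate. Limits of cofinality less than κ follow from the regularity of κ. At a limit of cofinality greater than κ, any κ distinct traces would already occur at an earlier stage.

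So let cf δ = κ. Call a small set $y$ *covered* if $y\subseteq K_\alpha$ for some α < δ. For such $y$, the induction hypothesis and Lemma 5.1 show that no new trace on $y$ appears at any stage in $(\alpha,\delta)$. Hence
$$\mathcal K_\delta{\restriction}y=\mathcal K_{\alpha+1}{\restriction}y\quad\text{is small.}\tag{7}$$

Write $\delta=\delta_0+\iota$, where ι is the last term of the Cantor normal form of δ, and let $\lambda=|\iota|$. Then cf ι = κ and κ ≤ λ ≤ μ.

Fix a small set $x$. Since $\mathcal K_{\delta_0}$ is thin, we need only count the traces $K_\alpha\cap x$ for $\delta_0\le\alpha<\delta$. By (7), it suffices to find fewer than κ covered subsets of $x$ such that each of these traces is contained in one of them. Put
$$y=x\cap\bigcup_{\delta_0\le\alpha<\delta}K_\alpha.$$

*Case 1: ι = λ.* Then cf λ = κ and $y\subseteq N_\lambda(\delta_0)$. By Lemma 5.2(1), $y$ is covered.

*Case 2: ι > λ and* cf λ ≥ κ. Configuration (∗) holds. Since cf δ = κ, there is $\beta\in E$ with $y\subseteq\bigcup_{\delta_0\le\alpha<\beta}K_\alpha$. By (6) and Lemma 5.2, this union is contained in $N_\lambda(\beta)$. So $y$ is again covered.

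*Case 3: ι > λ and θ =* cf λ < κ. By Lemma 5.3(4), the matrix $A$ stabilizes on $x$, say from $\beta^*\in E$ onward. For $i<\theta$, put
$$y_i=x\cap A(i,\beta^*).$$
Each $y_i$ is covered, by Lemma 5.2(1). Given $\alpha\in[\delta_0,\delta)$, choose $\beta\in E$ above α and $\beta^*$. By Lemma 5.3(1) and stabilization, for all large $i$ we have
$$K_\alpha\cap x\subseteq A(i,\beta)\cap x=y_i.$$
The θ sets $y_i$ are therefore as required. ∎

### 5.5. Applying the strong tree property

Use configuration (∗) with λ = μ, δ₀ = 0 and δ = ι = μ⁺. Since cf μ = ω, we obtain an ω-matrix $A$ on a club $E\subseteq\mu^+$.

By Lemma 5.2(1), every trace of $A(n,\beta)$ on a small set is also the trace of some $K_\gamma$. So the entries of $A$ form a thin family, by Proposition 5.4. By Lemma 4.2(a), $A$ stabilizes on every small set, since $\mu^+>\kappa^{+3}$.

We may therefore apply Lemma 2.1, using TP(κ,μ⁺), to the sets $A(n,\beta)\cap\mu^+$. Let $\langle b_n:n<\omega\rangle$ be the result.

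For $\alpha<\mu^+$, apply conclusion (b) to $x=\{\alpha\}$. Together with Lemma 5.3(1), it gives $\alpha\in b_n$ for almost all $n$. Thus $\bigcup_n b_n=\mu^+$, and we can fix $n$ with $|b_n|=\mu^+$.

By conclusion (a), every small subset of $b_n$ is contained in some $A(n,\beta)$, and hence in some $K_\gamma$. Each $K_\gamma$ has size κ, so $P_\kappa(K_\gamma\cap b_n)$ has a cofinal subset of size at most κ. It follows that $P_\kappa(b_n)$ has a cofinal subset of size at most μ⁺. Hence $u(\kappa,\mu^+)\le\mu^+$, contradicting the choice of μ.

We have proved $u(\kappa,\lambda)=\lambda$ for all successor cardinals λ > κ. It follows for all regular λ ≥ κ, because small subsets of such λ are bounded. Then
$$\lambda^{<\kappa}=u(\kappa,\lambda)\cdot2^{<\kappa}=\lambda\cdot2^{<\kappa}.$$

Finally, let μ > κ be any singular cardinal. Suppose first that cf μ = ω, and let $a$ be a countable set of regular cardinals in $(\kappa,\mu)$. As $x$ ranges over a cofinal subset of $P_\kappa\mu$, the functions $\sigma\mapsto\sup(x\cap\sigma)$ are cofinal in $\prod a$. Since $u(\kappa,\mu)\le\mu^+$, we get pp(μ) = μ⁺. If μ is also a strong limit, then $2^\mu=\mu^\omega\le(\mu^+)^{<\kappa}=\mu^+$.

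If cf μ > ω, the cardinals of cofinality ω are stationary in μ. Shelah [17, Chapter II, Claim 2.4] proved that pp(μ) = μ⁺ whenever pp(ν) = ν⁺ for stationarily many ν < μ. Silver's theorem gives the corresponding conclusion $2^\mu=\mu^+$ when μ is a strong limit. This completes the proof of Theorem B. ∎

## 6. Proof of Corollary C

(1) By Silver's theorem, the least cardinal μ at which SCH fails has cofinality ω and satisfies $\rho^\omega<\mu$ for all ρ < μ. Since μ > ℵₙ, Theorem A shows that μ must be a fixed point of the ℵ-function.

(2) Theorem A gives $2^\mu=\mu^+$. By Specker's theorem [19], this implies that there is a special $\mu^{++}$-Aronszajn tree. For the last assertion, take κ = ℵ₂ and $\mu=\aleph_{\omega^2}$.

(3) The assertion about singular strong limits follows from (2). Suppose that some κ satisfies (i), (ii) or (iii), and choose a singular strong limit μ > κ. Theorem B gives $2^\mu=\mu^+$, so the tree property fails at $\mu^{++}$. This contradicts the hypothesis. ∎
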